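\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\hyp}{\mathfrak{hyp}}
\newcommand{\foc}{\mathfrak{foc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\inv}{^{-1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
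\newtheorem{definition}[theorem]{Definition}

\title{Brauer pairs for covers of blocks and the invariance of hyperfocal quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if two blocks over a complete discrete valuation ring of characteristic zero are stably equivalent of Morita type, for instance if they are Morita or derived equivalent, then the quotients of their defect groups by their hyperfocal subgroups are isomorphic. Nothing is assumed about the vertices or sources of the equivalence. In particular, the focal quotients are isomorphic, which settles a question of Linckelmann. The proof uses Brauer pairs to classify the deformations of a block, as a bimodule, over group algebras of $p$-groups. We deduce that every such equivalence is graded by the hyperfocal quotient and descends to hyperfocal subalgebras.
\end{abstract}

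\maketitle

\section{Introduction}

A basic problem of block theory asks how much of the local structure of a block, meaning its defect group and fusion system, can be recovered from its module category or its derived category. Equivalences built from $p$-permutation bimodules preserve all of it. This was shown for splendid Rickard equivalences by Puig \cite{Pu99} and for $p$-permutation equivalences by Boltje and Perepelitsky \cite{BP}. Breland and Miller \cite{BM} linked the two results by introducing Brauer pairs for chain complexes. These arguments apply the Brauer construction to the equivalence itself, and so they are unavailable for a general equivalence. The general case is genuinely different: there are Morita equivalent blocks which admit no $p$-permutation equivalence \cite{Hu}.

Much less is known without a hypothesis on sources. Over a field of characteristic $p$, even an isomorphism of group algebras of $p$-groups need not give an isomorphism of the groups \cite{GMR}. Over a $p$-adic ring $\calO$ it does, by theorems of Roggenkamp and Scott \cite{RS} and Weiss \cite{We}. Puig \cite[Theorem 8.2]{Pu99} extended this to stable equivalences of Morita type in which one block is nilpotent. For an arbitrary block with defect group $D$ and fusion system $\calA$, the natural generalization of the defect group of a nilpotent block is the \textit{hyperfocal quotient} $D/\hyp(\calA)$. Its abelianization is the \textit{focal quotient} $D/\foc(\calA)$. Linckelmann \cite{Li} proved, for suitable $\calO$, that stable equivalences of Morita type preserve the \textit{rank} of the focal quotient, and he left open whether they preserve its isomorphism type. We are not aware of an earlier answer, even for Morita equivalences.

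The goal of this paper is to answer this question, and the corresponding question for the hyperfocal quotient. Our main result, which is Theorem \ref{thm:main} together with Corollary \ref{cor:focal}, is the following.

\begin{theorem}\label{intro:main}
Let $A$ and $B$ be blocks of $\calO G$ and $\calO H$ with defect groups $D$ and $E$ and fusion systems $\calA$ and $\calB$. Suppose that $A$ and $B$ are stably equivalent of Morita type or derived equivalent. Then
\[D/\hyp(\calA)\cong E/\hyp(\calB)\qquad\text{and}\qquad D/\foc(\calA)\cong E/\foc(\calB).\]
\end{theorem}

The method comes from \cite[Lemma 8.3]{BM}, which in turn adapts \cite{BP}. There, the Brauer construction at a Brauer pair $(P,e)$ is applied to $C\otimes_BC^*\simeq A$. One side becomes a direct sum indexed by group homomorphisms, while the other becomes the indecomposable bimodule $kC_G(P)e$. Thus exactly one homomorphism survives, and these homomorphisms assemble into a map which preserves fusion. We run this argument not on the equivalence, but on auxiliary bimodules which every equivalence can transport. Given a finite $p$-group $\Gamma$, a \textit{$\Gamma$-cover} of $A$ is an $(A,A)$-bimodule with a free $\Gamma$-action whose coinvariants are isomorphic to $A$. The definition involves only the algebra $A$, yet a theorem of Weiss shows that every cover is a $p$-permutation module. Its Brauer pairs then give the following classification, which is Theorem \ref{thm:classification}.

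\begin{theorem}
The isomorphism classes of $\Gamma$-covers of $A$ are in bijection, naturally in $\Gamma$, with the $\Gamma$-conjugacy classes of homomorphisms $D/\hyp(\calA)\to\Gamma$.
\end{theorem}

Theorem \ref{intro:main} follows by Yoneda's lemma. The use of Weiss's theorems on bimodules of blocks has a long history; see \cite{Pu99,HK,Li,BKL}. The difference here is that the normal subgroup in Weiss's theorem is the auxiliary group $\Gamma$, so no normal $p$-subgroup of $G$ is needed.

Puig \cite{Pu00} showed that a source algebra of $A$ is graded by $D/\hyp(\calA)$. The identity component is called a \textit{hyperfocal subalgebra}. We show that equivalences respect this grading automatically. This is Corollary \ref{cor:hyperfocal}.

\begin{theorem}\label{intro:graded}
Every stable equivalence of Morita type, Morita equivalence, or two-sided tilting complex between two blocks of positive defect is, after passing to source algebras, isomorphic to one which is graded by the hyperfocal quotient. Its identity component is an equivalence of the same kind between the hyperfocal subalgebras.
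\end{theorem}

Finally, we obtain statements about normal subgroups. These are Corollaries \ref{cor:principal} and \ref{cor:alternating}.

\begin{theorem}
\begin{enumerate}
\item If the principal blocks of $\calO G$ and $\calO H$ are derived equivalent, then $G/O^p(G)\cong H/O^p(H)$, and the principal blocks of $O^p(G)$ and $O^p(H)$ are derived equivalent.
\item Any two $2$-blocks of alternating groups of the same positive weight are splendidly Rickard equivalent.
\end{enumerate}
\end{theorem}

We make no claim about the isomorphism type of the whole defect group or fusion system.

The sections are arranged as follows. Section 2 treats $p$-permutation modules on which a $p$-group acts freely. Section 3 recalls Brauer pairs and hyperfocal subalgebras, and Section 4 fixes the notions of equivalence that we use. Section 5 defines covers and classifies them by their Brauer pairs. Section 6 proves the main theorem. Section 7 shows that equivalences are graded and derives the applications.

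\textbf{Notation and conventions:} Throughout, $\calO$ is a complete discrete valuation ring of characteristic $0$ whose residue field $k$ is algebraically closed of characteristic $p$. The letters $G,H,L$ denote finite groups, and $\Gamma$ always denotes a finite $p$-group. Algebras are free of finite rank over $\calO$, modules are finitely generated, and chain complexes are bounded. Hence the Krull--Schmidt theorem holds for modules and for complexes. We write $\otimes$ for $\otimes_\calO$ and $(-)^*$ for the dual over the ground ring. An $(\calO G,\calO H)$-bimodule is an $\calO[G\times H]$-module via $(g,h)m=gmh\inv$. Conjugation by $g$ is $c_g$. For a $p$-group $P$, we write $\Rep(P,\Gamma)$ for the set of $\Gamma$-conjugacy classes $[\psi]$ of homomorphisms $\psi\colon P\to\Gamma$, and $C_\Gamma(\psi)$ for the centralizer of $\psi(P)$.

\section{$p$-permutation modules with a free action of a $p$-group}

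We write $M(X)$ for the Brauer construction of a module $M$ at a $p$-subgroup $X$, and $\br_X$ for the Brauer homomorphism. The following properties are standard; see \cite{Br85} and \cite[Section 3 and Lemma 9.3]{BM}. Part (d) passes from $k$ to $\calO$ because homomorphisms between $p$-permutation modules lift.

\begin{prop}\label{prop:brauer}
Let $M$ be a $p$-permutation $\calO L$-module and let $X\leq L$ be a $p$-subgroup.
\begin{enumerate}
\item If $M=\calO\Omega$ for an $L$-set $\Omega$, then $M(X)$ has basis $\Omega^X$. In general, $M^*(X)\cong M(X)^*$ naturally in $M$.
\item If $X$ is normal in a $p$-subgroup $Y$ and $i\in kN_L(X)$ is a $Y$-fixed idempotent, then $(iM(X))(Y)\cong\br_Y(i)M(Y)$.
\item If $M$ is indecomposable, its vertices are the maximal $p$-subgroups $X$ with $M(X)\neq0$. For a vertex $X$, the $k[N_L(X)/X]$-module $M(X)$ is projective and determines $M$ up to isomorphism.
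\item A homomorphism $f$ of $p$-permutation $\calO L$-modules is split surjective if $f(X)$ is surjective for every $p$-subgroup $X$.
\end{enumerate}
\end{prop}

The next lemma goes back to Bouc \cite{Bo}. Its proof is the one used for \cite[Theorem 9.4]{BM}.

\begin{lemma}\label{lem:peel}
Let $N$ be a complex of $p$-permutation $\calO L$-modules such that every $N(X)$ has homology only in degree $0$. Then $N$ is the direct sum of a contractible complex and a module in degree $0$.
\end{lemma}

\begin{proof}
Suppose that the lowest nonzero term $N_m$ has $m<0$. Then $N_{m+1}\to N_m$ is split surjective by Proposition \ref{prop:brauer}(d), so we may remove a contractible summand containing $N_m$. Repeating this removes all terms of negative degree. The same argument applied to the dual complex removes all terms of positive degree.
\end{proof}

\begin{definition}
A module with an action of $\Gamma$ is \textit{$\Gamma$-free} if it is free over $\calO\Gamma$. Its module of coinvariants is $M_\Gamma:=\calO\otimes_{\calO\Gamma}M$. For a homomorphism $\theta\colon\Gamma\to\Gamma'$ of $p$-groups, we set $\theta_*M:=\calO\Gamma'\otimes_{\calO\Gamma}M$.
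\end{definition}

Since $\calO\Gamma$ is local, summands of $\Gamma$-free modules are $\Gamma$-free, and $M_\Gamma=0$ only if $M=0$. The following theorem is due to Weiss for $\calO=\mathbb{Z}_p$. It is the only place where we need $\calO$ to have characteristic $0$.

\begin{theorem}[{\cite{We}, \cite[Theorem 1.2]{MSZ}}]\label{thm:weiss}
Let $S$ be a finite $p$-group, let $N\trianglelefteq S$, and let $M$ be an $\calO S$-lattice. If $M$ is free over $\calO N$ and $M^N$ is a permutation $\calO[S/N]$-module, then $M$ is a permutation $\calO S$-module.
\end{theorem}

\begin{corollary}\label{cor:weiss}
Let $M$ be a $\Gamma$-free $\calO[L\times\Gamma]$-module. If $M_\Gamma$ is a $p$-permutation $\calO L$-module, then $M$ is a $p$-permutation module.
\end{corollary}

\begin{proof}
Multiplication by $\sum_{\gamma\in\Gamma}\gamma$ induces an isomorphism $M_\Gamma\cong M^\Gamma$ of $\calO L$-modules. Apply Theorem \ref{thm:weiss} to the normal subgroup $\Gamma$ of a Sylow $p$-subgroup of $L\times\Gamma$.
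\end{proof}

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item Let $\Lambda$ be a symmetric $\calO$-algebra and let $M$ be a $\Gamma$-free $\Lambda\otimes\calO\Gamma$-module. If $M_\Gamma=Y\oplus P$ with $P$ a projective $\Lambda$-module, then $M\cong M'\oplus(P\otimes\calO\Gamma)$ with $M'_\Gamma\cong Y$. In particular, if $M_\Gamma$ is projective, then so is $M$.
\item Let $R\in\{\calO,k\}$ and let $N$ be a complex of free $R\Gamma$-modules. Suppose that the homology of $N_\Gamma$ is $R$-free and lies in degree $0$. Then the homology of $N$ is $R\Gamma$-free and lies in degree $0$, and the natural map $H_0(N)_\Gamma\to H_0(N_\Gamma)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The module $P\otimes\calO\Gamma$ is projective, so the map $P\otimes\calO\Gamma\to P\subseteq M_\Gamma$ lifts to a map $f\colon P\otimes\calO\Gamma\to M$. This is a map of free modules over the local ring $\calO\Gamma$ which is injective modulo the radical. Hence it is split injective over $\calO\Gamma$, and so over $\calO$. Projective modules over the symmetric algebra $\Lambda\otimes\calO\Gamma$ are injective relative to $\calO$, so $f$ splits. Take $M'$ to be its cokernel.

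(b) Write $N$ as the sum of a contractible complex and a complex $N'$ whose differentials vanish modulo the radical of $R\Gamma$. The homology of $k\otimes_{R\Gamma}N=k\otimes_RN_\Gamma$ is $k\otimes_{R\Gamma}N'$, and by hypothesis it lies in degree $0$. Thus $N'$ is a free module in degree $0$, and all the claims follow.
\end{proof}

Let $X\leq L$ be a $p$-subgroup and $\psi\colon X\to\Gamma$ a homomorphism, with graph $X_\psi\leq L\times\Gamma$. For an $\calO[L\times\Gamma]$-module $M$, the projection $M\to M_\Gamma$ induces a map
\[\rho_\psi\colon M(X_\psi)\to M_\Gamma(X).\]
It is natural in $M$ and equivariant for the projection $N_{L\times\Gamma}(X_\psi)\to N_L(X)$. In particular, it is $kC_L(X)$-linear. Its image depends only on $[\psi]$.

\begin{lemma}\label{lem:decomp}
Let $M$ be a $\Gamma$-free $p$-permutation $\calO[L\times\Gamma]$-module.
\begin{enumerate}
\item Every $p$-subgroup $Y\leq L\times\Gamma$ with $M(Y)\neq0$ is of the form $X_\psi$.
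\item The module $M(X_\psi)$ is free over $kC_\Gamma(\psi)$, and $\rho_\psi$ induces an isomorphism $M(X_\psi)_{C_\Gamma(\psi)}\cong\im\rho_\psi$.
\item We have $M_\Gamma(X)=\bigoplus_{[\psi]\in\Rep(X,\Gamma)}\im\rho_\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each statement concerns only the restriction of $M$ to a $p$-group $X\times\Gamma$, where in (a) we take $X$ to be the image of $Y$ in $L$. So we may assume $M=\calO\Omega$ for an $(X\times\Gamma)$-set $\Omega$, on which $\Gamma$ must act freely. Point stabilizers meet $\Gamma$ trivially, which gives (a).

The modules $M(X_\psi)$ and $M_\Gamma(X)$ have bases $\Omega^{X_\psi}$ and $(\Omega/\Gamma)^X$, and $\rho_\psi$ sends a point to its $\Gamma$-orbit. An orbit $\Gamma\omega$ is fixed by $X$ if and only if the stabilizer of $\omega$ is $X_\psi$ for some $\psi$. In that case the stabilizer of $\gamma\omega$ is $X_{c_\gamma\circ\psi}$. Hence each $X$-fixed orbit meets $\Omega^{X_\psi}$ for exactly one class $[\psi]$, and the intersection is a single free $C_\Gamma(\psi)$-orbit. This proves (b) and (c).
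\end{proof}

\section{Block-theoretic preliminaries}

For the material of this section we refer to \cite[Parts I and IV]{AKO} and \cite{LiBook}. Let $A=\calO Ga$ be a block algebra. An \textit{$A$-Brauer pair} $(P,e)$ consists of a $p$-subgroup $P\leq G$ and a block idempotent $e$ of $kC_G(P)$ with $\br_P(a)e=e$. Writing $\Delta P=\{(x,x)\mid x\in P\}$, we have
\[A(\Delta P)=\bigoplus_e kC_G(P)e,\]
where $(P,e)$ runs over the $A$-Brauer pairs with first component $P$. The order on Brauer pairs is generated by the relation $(Q,f)\trianglelefteq(P,e)$, which means that $Q\trianglelefteq P$, that $f$ is $P$-stable, and that $\br_P(f)e=e$. All maximal $A$-Brauer pairs are $G$-conjugate.

Fix a maximal pair $(D,e_D)$. The bimodule $A$ is an indecomposable $p$-permutation module with vertex $\Delta D$. For $P\leq D$ there is a unique $e_P$ with $(P,e_P)\leq(D,e_D)$. The fusion system $\calA$ of $A$ satisfies $\Aut_\calA(P)=\{c_g\mid g\in N_G(P,e_P)\}$.

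\begin{definition}
The \textit{hyperfocal subgroup} $\hyp(\calA)$ is generated by the elements $\alpha(x)x\inv$, where $x\in P\leq D$ and $\alpha\in\Aut_\calA(P)$ has order prime to $p$. It is normal in $D$, and we set $\overline{D}:=D/\hyp(\calA)$.
\end{definition}

\begin{remark}\label{rem:hyp}
We use three standard facts; see \cite[Section I.7]{AKO}. The focal subgroup is $\foc(\calA)=\hyp(\calA)[D,D]$. The block $A$ is nilpotent if and only if $\hyp(\calA)=1$. If $\calA$ is the fusion system of a finite group $L$ with Sylow $p$-subgroup $D$, then $\hyp(\calA)=D\cap O^p(L)$.
\end{remark}

A \textit{source idempotent} is a primitive idempotent $i\in A^D$ with $\br_D(i)e_D\neq0$. It satisfies $AiA=A$, so the \textit{source algebra} $iAi$ is Morita equivalent to $A$.

\begin{theorem}[{\cite[Theorem 1.8]{Pu00}}]\label{thm:puig}
The source algebra $iAi$ has a $D$-stable unital subalgebra $\mathbb{A}$ such that $\mathbb{A}\cap Di=\hyp(\calA)i$ and $iAi=\bigoplus_u\mathbb{A}u$, where $u$ runs over a transversal of $\hyp(\calA)$ in $D$.
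\end{theorem}

Any such $\mathbb{A}$ is called a \textit{hyperfocal subalgebra} of $A$. We write $\Lambda_{(x)}$ for the component of degree $x$ of a graded algebra $\Lambda$, and similarly for graded bimodules and complexes.

\begin{definition}\label{def:adapted}
An \textit{adapted $\Gamma$-grading} for $A$ consists of an idempotent $i\in A^D$ with $AiA=A$ and $\br_D(i)e_D\neq0$, a $\Gamma$-grading of the algebra $\Lambda=iAi$, and a surjective homomorphism $\psi\colon D\to\Gamma$ such that $di\in\Lambda_{(\psi(d))}$ for all $d\in D$.
\end{definition}

Every component of an adapted grading contains a unit. By Theorem \ref{thm:puig}, a hyperfocal subalgebra is the identity component of an adapted $\overline{D}$-grading in which $\psi$ is the canonical projection.

For the rest of the paper, $B=\calO Hb$ is a second block algebra, with maximal Brauer pair $(E,f_E)$, fusion system $\calB$, and hyperfocal quotient $\overline{E}$.

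\section{Stable, derived, and splendid equivalences}

A bimodule is \textit{biprojective} if it is projective as a left module and as a right module.

\begin{definition}
Let $\Lambda$ and $\Lambda'$ be algebras, and let $C$ be a complex of biprojective $(\Lambda,\Lambda')$-bimodules. Suppose that there is a complex $C'$ of biprojective $(\Lambda',\Lambda)$-bimodules with
\[C\otimes_{\Lambda'}C'\sim\Lambda\qquad\text{and}\qquad C'\otimes_\Lambda C\sim\Lambda'.\]
\begin{enumerate}
\item If $C$ and $C'$ are modules and $\sim$ denotes isomorphism in the stable category of bimodules, then $C$ is a \textit{stable equivalence of Morita type}.
\item If $\sim$ denotes isomorphism in the derived category, then $C$ is a \textit{two-sided tilting complex}.
\item If $\sim$ denotes homotopy equivalence, then $C$ is a \textit{Rickard equivalence}. It is \textit{splendid} if $\Lambda$ and $\Lambda'$ are blocks and the terms of $C$ are $p$-permutation bimodules.
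\end{enumerate}
\end{definition}

An $\calO$-linear derived equivalence between blocks yields a two-sided tilting complex \cite{Ri91}. A $p$-permutation bimodule is biprojective exactly when its vertices are twisted diagonal. Together with the next remark, this shows that (c) agrees with \cite[Definition 5.2]{BM}.

\begin{remark}\label{rem:adjoint}
Suppose that $\Lambda$ and $\Lambda'$ are symmetric. Then $C^\vee:=\Hom_\Lambda(C,\Lambda)\cong C^*$ has biprojective terms. The canonical maps
\[\varepsilon\colon C\otimes_{\Lambda'}C^\vee\to\Lambda\qquad\text{and}\qquad\eta\colon\Lambda'\to\End_\Lambda(C)\cong C^\vee\otimes_\Lambda C\]
are the counit and unit of an adjunction. Tensoring with biprojective bimodules respects each meaning of $\sim$, and an adjoint of an invertible $1$-morphism is its inverse. Therefore, if $C$ is an equivalence, then $\varepsilon$ and $\eta$ are isomorphisms in the corresponding category, and we may take $C'=C^\vee$.
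\end{remark}

Say that a complex $Y$ of modules over an algebra is \textit{truncated at $n$} if $Y_m=0$ for $m>n$ and $Y_m$ is projective for $m<n$.

\begin{lemma}\label{lem:truncated}
\begin{enumerate}
\item If $Y$ and $Y'$ are truncated at $n$, then the morphisms $Y\to Y'$ in the homotopy category and in the derived category coincide.
\item Every two-sided tilting complex is isomorphic in the derived category to a truncated one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Replacing $Y_n$ by a projective resolution gives a projective resolution $P\to Y$. Since $Y'$ vanishes above degree $n$, chain maps $P\to Y'$ and homotopies between them are the same as those for $Y$.

(b) Take a projective resolution $P$ of the complex of bimodules, and replace its terms of degree at least $n$ by the cokernel of $P_{n+1}\to P_n$. The complex is perfect on both sides, so for large $n$ this cokernel is biprojective and the homology is unchanged.
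\end{proof}

\begin{definition}\label{def:equiv}
By an \textit{equivalence} between the blocks $A$ and $B$ we mean one of the following:
\begin{itemize}
\item a stable equivalence of Morita type, where $D\neq1$ (the \textit{stable case});
\item a truncated two-sided tilting complex (the \textit{derived case});
\item a splendid Rickard equivalence (the \textit{splendid case}).
\end{itemize}
The word \textit{negligible} means projective in the stable case and contractible in the other two cases.
\end{definition}

A Morita equivalence is a two-sided tilting complex truncated at $0$. If there is a stable equivalence of Morita type, then $A$ is a projective bimodule if and only if $B$ is. Thus $D=1$ if and only if $E=1$, and nothing is lost by excluding this case.

\begin{remark}\label{rem:indec}
An equivalence $C$ is the sum of a negligible complex and an indecomposable one which is not negligible. Indeed, its endomorphism ring in the stable or homotopy category is isomorphic to that of the bimodule $A$; in the derived case this uses Lemma \ref{lem:truncated}(a). The latter ring is a nonzero quotient of $Z(A)$, and hence local. The indecomposable summand is an equivalence of the same kind.
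\end{remark}

\section{Brauer pairs for covers}

\begin{definition}
A \textit{$\Gamma$-cover} of an algebra $\Lambda$ is a $\Gamma$-free $\Lambda\otimes\Lambda^{\op}\otimes\calO\Gamma$-module $T$ such that $T_\Gamma\cong\Lambda$ as $(\Lambda,\Lambda)$-bimodules. We denote the set of isomorphism classes of $\Gamma$-covers by $\Cov(\Lambda,\Gamma)$.
\end{definition}

If $\theta\colon\Gamma\to\Gamma'$ is a homomorphism, then $\theta_*T$ is a $\Gamma'$-cover, and its isomorphism class depends only on $[\theta]$. Thus $\Cov(\Lambda,-)$ is a functor on the category $\mathcal{P}$ whose objects are the finite $p$-groups and whose morphism sets are the sets $\Rep(\Gamma,\Gamma')$.

Gradings give rise to covers. If $\Lambda$ is $\Gamma$-graded, let $T_\Lambda:=\Lambda\otimes\calO\Gamma$, with actions
\begin{equation}\label{eq:TLambda}
u(m\otimes z)v=umv\otimes xz\qquad\text{and}\qquad\gamma(m\otimes z)=m\otimes z\gamma\inv
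\end{equation}
for $u\in\Lambda_{(x)}$, $m,v\in\Lambda$, and $z,\gamma\in\Gamma$. This is a $\Gamma$-cover of $\Lambda$.

Now let $T$ be a $\Gamma$-cover of the block $A$, and fix an isomorphism $T_\Gamma\cong A$. Every nonzero summand of $T$ has nonzero coinvariants, so $T$ is indecomposable. By Corollary \ref{cor:weiss}, it is a $p$-permutation $\calO[G\times G\times\Gamma]$-module. For a $p$-subgroup $P\leq G$ and a homomorphism $\psi\colon P\to\Gamma$, set
\[\Delta_\psi P:=\{(x,x,\psi(x))\mid x\in P\}.\]
Then $T(\Delta_\psi P)$ is a $(kC_G(P),kC_G(P))$-bimodule. The next statement is the counterpart for covers of \cite[Lemma 8.3]{BM}.

\begin{lemma}\label{lem:unique}
Let $(P,e)$ be an $A$-Brauer pair. There is a unique class $[\psi]\in\Rep(P,\Gamma)$ such that $eT(\Delta_\psi P)\neq0$. For this class, $\rho_\psi$ maps $eT(\Delta_\psi P)$ onto $kC_G(P)e$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:decomp}(c), we have a decomposition of bimodules
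\[kC_G(P)e=eA(\Delta P)=\bigoplus_{[\psi]}e\im\rho_\psi.\]
The left-hand side is indecomposable, so exactly one summand is nonzero. By Lemma \ref{lem:decomp}(b), the summand $e\im\rho_\psi$ is the module of coinvariants of $eT(\Delta_\psi P)$ under a $p$-group. Hence it vanishes if and only if $eT(\Delta_\psi P)$ does.
\end{proof}

\begin{definition}
We call the class in Lemma \ref{lem:unique} the \textit{label} of $T$ at $(P,e)$, and denote it by $\lambda_T(P,e)$.
\end{definition}

\begin{prop}\label{prop:labels}
Let $(P,e)$ be an $A$-Brauer pair.
\begin{enumerate}
\item For $g\in G$, we have $\lambda_T({}^gP,{}^ge)\circ c_g=\lambda_T(P,e)$.
\item If $(Q,f)\leq(P,e)$, then $\lambda_T(Q,f)$ is the restriction of $\lambda_T(P,e)$ to $Q$.
\item For $\theta\colon\Gamma\to\Gamma'$, we have $\lambda_{\theta_*T}(P,e)=\theta\circ\lambda_T(P,e)$.
\item The homomorphisms in the class $\lambda_T(D,e_D)$ are trivial on $\hyp(\calA)$.
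\end{enumerate}
\end{prop}

\begin{proof}
For (a)--(c), let $[\psi]=\lambda_T(P,e)$.

(a) The element $(g,g,1)$ maps $eT(\Delta_\psi P)$ isomorphically onto ${}^ge\,T(\Delta_{\psi\circ c_g\inv}{}^gP)$.

(b) We may assume that $(Q,f)\trianglelefteq(P,e)$. By Proposition \ref{prop:brauer}(b),
\[\big(fT(\Delta_{\psi|_Q}Q)\big)(\Delta_\psi P)\cong\br_P(f)T(\Delta_\psi P)\supseteq eT(\Delta_\psi P)\neq0.\]
Hence $fT(\Delta_{\psi|_Q}Q)\neq0$.

(c) The projection $T\to A$ factors through the canonical map $T\to\theta_*T$. Therefore the nonzero map $eT(\Delta_\psi P)\to kC_G(P)e$ factors through $e(\theta_*T)(\Delta_{\theta\circ\psi}P)$.

(d) Let $[\psi]=\lambda_T(D,e_D)$, let $P\leq D$, and let $\alpha\in\Aut_\calA(P)$ have order prime to $p$. By (a) and (b), there is $\gamma\in\Gamma$ with $\psi\circ\alpha=c_\gamma\circ\psi$ on $P$. Then $\psi\circ\alpha^n=c_\gamma^n\circ\psi$ on $P$ for all $n\geq 0$. Choose $n$ divisible by $|\Gamma|$ and congruent to $1$ modulo the order of $\alpha$. We obtain $\psi\circ\alpha=\psi$ on $P$.
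\end{proof}

By (d), the label $\lambda_T(D,e_D)$ defines an element $\lambda(T)\in\Rep(\overline{D},\Gamma)$. We identify homomorphisms on $\overline{D}$ with their inflations to $D$.

\begin{lemma}\label{lem:gradedlabel}
Let $(i,\Lambda,\psi)$ be an adapted $\Gamma$-grading for $A$. Then $T:=Ai\otimes_\Lambda T_\Lambda\otimes_\Lambda iA$ is a $\Gamma$-cover of $A$ with $\lambda(T)=[\psi]$.
\end{lemma}

\begin{proof}
The bimodules $Ai$ and $iA$ induce a Morita equivalence, so $T$ is $\Gamma$-free and $T_\Gamma\cong Ai\otimes_\Lambda iA\cong A$. By \eqref{eq:TLambda}, the element $i\otimes(i\otimes1)\otimes i$ is fixed by $\Delta_\psi D$. Its image in $A(\Delta D)$ is $\br_D(i)$, and $e_D\br_D(i)\neq0$. Hence $e_DT(\Delta_\psi D)\neq0$.
\end{proof}

\begin{theorem}\label{thm:classification}
The map $\lambda\colon\Cov(A,\Gamma)\to\Rep(\overline{D},\Gamma)$ is a bijection, natural in $\Gamma$.
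\end{theorem}

\begin{proof}
Naturality is Proposition \ref{prop:labels}(c). By Theorem \ref{thm:puig} and Lemma \ref{lem:gradedlabel}, there is a $\overline{D}$-cover $T$ with $\lambda(T)=[\mathrm{id}]$. Then $\lambda(\theta_*T)=[\theta]$ for every $\theta\colon\overline{D}\to\Gamma$, so $\lambda$ is surjective.

For injectivity, let $T$ be a $\Gamma$-cover with $\lambda(T)=[\psi]$. We show that $\psi$ determines $T$. Set $X:=\Delta_\psi D$, so that $T(X)\neq0$. If $T(Y)\neq0$ for a $p$-subgroup $Y$, then by Lemma \ref{lem:decomp} the group $Y$ maps isomorphically onto a subgroup $Z\leq G\times G$ with $A(Z)\neq0$. Thus $|Y|\leq|D|$, and $X$ is a vertex of $T$.

Set $N:=N_{G\times G\times\Gamma}(X)$ and $K:=N\cap\Gamma=C_\Gamma(\psi)$, which is a normal $p$-subgroup of $N$. Let $\epsilon$ be the sum of the idempotents $e$ for which $(D,e)$ is an $A$-Brauer pair with label $[\psi]$. All $A$-Brauer pairs $(D,e)$ are conjugate to $(D,e_D)$, so by Proposition \ref{prop:labels}(a) the idempotent $\epsilon$ depends only on $\psi$. Lemmas \ref{lem:decomp}(b) and \ref{lem:unique} give an isomorphism of $kN$-modules
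\[T(X)_K\cong\im\rho_\psi=\epsilon A(\Delta D).\]
The $k[N/X]$-module $T(X)$ is projective, and the augmentation ideal of the normal $p$-subgroup $KX/X$ lies in the radical of $k[N/X]$. Hence $T(X)$ is a projective cover of $\epsilon A(\Delta D)$. By Proposition \ref{prop:brauer}(c), this determines $T$.
\end{proof}

\section{Invariance of the hyperfocal quotient}

In this section, $C$ is an equivalence between $A$ and $B$ in the sense of Definition \ref{def:equiv}. The symbol $\sim$ denotes isomorphism in the corresponding stable, derived, or homotopy category, also for modules with an additional action of $\Gamma$.

By Lemma \ref{lem:lift}(a), a $\Gamma$-cover $T$ of $B$ is projective over $B\otimes\calO\Gamma$ and over $B^{\op}\otimes\calO\Gamma$. So tensoring with $T$ over $B$, on either side, sends projective bimodules to modules which are projective for the bimodule and $\Gamma$-actions together. It also preserves quasi-isomorphisms and homotopy equivalences. Thus it respects $\sim$ in all three cases.

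\begin{prop}\label{prop:transport}
Let $T$ be a $\Gamma$-cover of $B$.
\begin{enumerate}
\item There is a $\Gamma$-cover ${}^CT$ of $A$, unique up to isomorphism, with $C\otimes_BT\otimes_BC^\vee\sim{}^CT$.
\item The map $T\mapsto{}^CT$ is a bijection $\Cov(B,\Gamma)\to\Cov(A,\Gamma)$, natural in $\Gamma$.
\item The complexes $C\otimes_BT$ and ${}^CT\otimes_AC$ become isomorphic after adding negligible summands.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Set $N:=C\otimes_BT\otimes_BC^\vee$. The terms of $C$ and $C^\vee$ are biprojective, so the terms of $N$ are $\Gamma$-free. Moreover,
\[N_\Gamma\cong C\otimes_BC^\vee\sim A.\]

In the stable case, $N_\Gamma$ is the sum of $A$ and a projective bimodule. By Lemma \ref{lem:lift}(a), $N$ is the sum of a cover and a projective module.

In the derived case, Lemma \ref{lem:lift}(b) shows that $N\sim H_0(N)$ and that $H_0(N)$ is a cover.

In the splendid case, the terms of $C\otimes_BC^\vee$ are $p$-permutation modules by \cite[Lemma 7.2]{BP}. By Corollary \ref{cor:weiss}, so are the terms of $N$. Let $Y$ be a $p$-subgroup with $N(Y)\neq0$. By Lemma \ref{lem:decomp}, we have $Y=X_\psi$, and $N(Y)$ is a complex of free $kC_\Gamma(\psi)$-modules whose coinvariants form a direct summand of $N_\Gamma(X)\simeq A(X)$. By Lemma \ref{lem:lift}(b), the homology of $N(Y)$ lies in degree $0$. Now Lemma \ref{lem:peel} shows that $N$ is homotopy equivalent to a summand of $N_0$. This summand is $\Gamma$-free with coinvariants $A$.

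For uniqueness, note that modules which are isomorphic in the derived or homotopy category are isomorphic. In the stable case, covers of $A$ are indecomposable, and they are not projective because $D\neq1$. So the same conclusion holds there.

(b) The same construction applies to $C^\vee$, since (a) did not use truncation. It gives an inverse map, because
\[C^\vee\otimes_AC\otimes_BT\otimes_BC^\vee\otimes_AC\sim T,\]
and similarly on the other side. For naturality, $\theta_*$ commutes with the tensor products. It preserves projective modules and homotopy equivalences, and it agrees with its derived functor on complexes of $\Gamma$-free modules. Hence ${}^C(\theta_*T)\cong\theta_*({}^CT)$.

(c) We have ${}^CT\otimes_AC\sim C\otimes_BT\otimes_BC^\vee\otimes_AC\sim C\otimes_BT$. This is the claim in the stable and splendid cases. In the derived case, if $C$ is truncated at $n$, then so are both complexes. They are therefore homotopy equivalent by Lemma \ref{lem:truncated}(a).
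\end{proof}

\begin{theorem}\label{thm:main}
Let $C$ be an equivalence between $A$ and $B$. There is an isomorphism $\theta_C\colon\overline{E}\to\overline{D}$, unique up to inner automorphisms, such that
\[\lambda({}^CT)\circ\theta_C=\lambda(T)\]
for every finite $p$-group $\Gamma$ and every $\Gamma$-cover $T$ of $B$.
\end{theorem}

\begin{proof}
Theorem \ref{thm:classification} and Proposition \ref{prop:transport}(b) give isomorphisms of functors on $\mathcal{P}$,
\[\Rep(\overline{D},-)\cong\Cov(A,-)\cong\Cov(B,-)\cong\Rep(\overline{E},-).\]
By Yoneda's lemma, their composite is precomposition with a unique isomorphism $\overline{E}\to\overline{D}$ in $\mathcal{P}$. An isomorphism in $\mathcal{P}$ is the conjugacy class of a group isomorphism.
\end{proof}

\begin{corollary}\label{cor:focal}
Suppose that $A$ and $B$ are stably equivalent of Morita type or derived equivalent.
\begin{enumerate}
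\item We have $D/\hyp(\calA)\cong E/\hyp(\calB)$ and $D/\foc(\calA)\cong E/\foc(\calB)$.
\item We have $|\hyp(\calA)|=|\hyp(\calB)|$ and $|\foc(\calA)|=|\foc(\calB)|$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first isomorphism is Theorem \ref{thm:main}, apart from the trivial case $D=E=1$. The second follows by abelianizing, using Remark \ref{rem:hyp}. Part (b) follows since such equivalences are well known to preserve the order of a defect group; see \cite{Br94,LiBook}.
\end{proof}

\begin{remark}
If $A$ is nilpotent, then the corollary says that $B$ is nilpotent and $D\cong E$, which is Puig's theorem \cite[Theorem 8.2]{Pu99}. The invariance of the hyperfocal quotient fails over $k$, by the examples of \cite{GMR}.
\end{remark}

We next identify $\theta_C$ in the splendid case. For an isomorphism $\phi\colon Q\to P$, write $\Delta(P,\phi,Q)=\{(\phi(y),y)\mid y\in Q\}$. Following \cite{BM}, the pair $(\Delta(P,\phi,Q),e\otimes f^*)$ is a \textit{$C$-Brauer pair} if $eC(\Delta(P,\phi,Q))f$ is not contractible over the stabilizer of the pair. By \cite[Theorem 8.5 and Corollary 8.8]{BM}, this complex is then a splendid Rickard equivalence between $kC_G(P)e$ and $kC_H(Q)f$. Moreover, there is a $C$-Brauer pair of the form $(\Delta(D,\phi,E),e_D\otimes f_E^*)$, and for any such pair $\phi$ is an isomorphism from $\calB$ to $\calA$.

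\begin{prop}\label{prop:splendid}
Let $C$ be a splendid Rickard equivalence and let $(\Delta(P,\phi,Q),e\otimes f^*)$ be a $C$-Brauer pair. For every $\Gamma$-cover $T$ of $B$,
\[\lambda_{{}^CT}(P,e)\circ\phi=\lambda_T(Q,f).\]
In particular, if $(\Delta(D,\phi,E),e_D\otimes f_E^*)$ is a $C$-Brauer pair, then $\theta_C$ is induced by $\phi$.
\end{prop}

\begin{proof}
Set $X:=\Delta(P,\phi,Q)$, and identify homomorphisms on $X$ with homomorphisms on $Q$. Both $Y:=C\otimes_BT$ and $Y':={}^CT\otimes_AC$ are complexes of $\Gamma$-free modules with coinvariants $C$. By Corollary \ref{cor:weiss}, their terms are $p$-permutation modules.

Let $[\psi]=\lambda_T(Q,f)$. By Lemma \ref{lem:unique}, there is an element $t\in T$ which is fixed by $\Delta_\psi Q$ and maps to $f$ in $B(\Delta Q)$. If $c\in C_n$ is fixed by $X$, then $c\otimes t$ is fixed by $X_\psi$, and its image in $C_n(X)$ is the image of $c$ multiplied by $f$. Thus the image of $\rho_\psi\colon Y(X_\psi)\to C(X)$ contains $C(X)f$. By Lemma \ref{lem:decomp}, it follows that $eY(X_\chi)f=0$ for $[\chi]\neq[\psi]$, and that the $C_\Gamma(\psi)$-coinvariants of $eY(X_\psi)f$ are $eC(X)f$. The latter complex is not acyclic, so $eY(X_\psi)f$ is not contractible over $kC_\Gamma(\psi)$.

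The same argument on the other side shows that $eY'(X_\chi)f=0$ unless $[\chi]=\lambda_{{}^CT}(P,e)\circ\phi$. Since $Y\simeq Y'$ by Proposition \ref{prop:transport}(c), we have $eY'(X_\psi)f\neq0$. This proves the formula. The last claim follows from the uniqueness in Theorem \ref{thm:main}.
\end{proof}

\section{Graded structure of equivalences}

We now show that equivalences respect gradings by $p$-groups. The first lemma is a form of Green's indecomposability theorem for graded algebras (compare \cite{Da}), and we include the short proof. Differentials of graded complexes are required to preserve the $\Gamma$-grading.

\begin{lemma}\label{lem:green}
Let $\Lambda$ and $\Lambda'$ be $\Gamma$-graded algebras, and let $W$ be an indecomposable complex of graded $(\Lambda,\Lambda')$-bimodules. Then $W$ is indecomposable as a complex of ungraded bimodules.
\end{lemma}

\begin{proof}
Choose a central series $\Gamma=\Gamma_0>\dots>\Gamma_n=1$ with factors of order $p$. Let $R_m$ be the ring of those chain endomorphisms of the ungraded complex which preserve the induced $\Gamma/\Gamma_m$-grading. Then $R_n$ is local, and we must show that $R_0$ is local.

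The group $Z=\Gamma_m/\Gamma_{m+1}$ is central in $\Gamma/\Gamma_{m+1}$. So for $f\in R_m$ and $z\in Z$, the component of $f$ which multiplies $\Gamma/\Gamma_{m+1}$-degrees by $z$ is again a chain map of bimodules. Thus $R_m$ is $Z$-graded with identity component $R_{m+1}$. After reducing modulo the maximal ideal of $\calO$, it suffices to show that a finite-dimensional $Z$-graded $k$-algebra $R$ is local if $R_{(1)}$ is local.

Let $I$ be the span of the homogeneous non-units of $R$. It is an ideal. Each homogeneous non-unit is nilpotent, since its $p$-th power is a non-unit of $R_{(1)}$. A nonzero product of matrix algebras is not spanned by nilpotent elements, so $I$ lies in the radical of $R$. If $R$ has no homogeneous unit of nontrivial degree, then $R/I=k$. If $t$ is such a unit, then $R=\bigoplus_{s=0}^{p-1}R_{(1)}t^s$, and $R/I$ is a quotient of the local ring $k[t]/(t^p-c)$ for some $c\in k$. In both cases $R$ is local.
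\end{proof}

The passage from a graded equivalence to its identity component, in the second half of the next proof, is due to Marcus \cite{Ma96}.

\begin{theorem}\label{thm:graded}
Let $C$ be an indecomposable equivalence between $A$ and $B$. Let $(i,\Lambda,\psi)$ and $(j,\Lambda',\psi')$ be adapted $\Gamma$-gradings for $A$ and $B$ such that $[\psi\circ\theta_C]=[\psi']$.
\begin{enumerate}
\item The complex $W:=iCj$ admits the structure of a complex of $\Gamma$-graded $(\Lambda,\Lambda')$-bimodules.
\item According to the kind of $C$, the identity component $W_{(1)}$ is a stable equivalence of Morita type, a two-sided tilting complex, or a Rickard equivalence between $\Lambda_{(1)}$ and $\Lambda'_{(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $T:=Bj\otimes_{\Lambda'}T_{\Lambda'}\otimes_{\Lambda'}jB$. By Lemma \ref{lem:gradedlabel} and Theorem \ref{thm:main}, we have $\lambda(T)=[\psi']$ and $\lambda({}^CT)=[\psi]$. Hence ${}^CT\cong Ai\otimes_\Lambda T_\Lambda\otimes_\Lambda iA$ by Theorem \ref{thm:classification}. Multiplying the complexes in Proposition \ref{prop:transport}(c) by $i$ and $j$, we find that
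\begin{equation}\label{eq:intertwine}
W\otimes_{\Lambda'}T_{\Lambda'}\qquad\text{and}\qquad T_\Lambda\otimes_\Lambda W
\end{equation}
become isomorphic after adding negligible summands.

Given a $\Lambda\otimes\Lambda'^{\op}\otimes\calO\Gamma$-module $M$, define a new $(\Lambda,\Lambda')$-bimodule by keeping the left action and letting $v\in\Lambda'_{(y)}$ act on the right by $m\mapsto y\inv(mv)$. This is an additive functor. It sends the free module of rank one to a free bimodule with basis $\Gamma$, so it preserves negligible complexes.

Both complexes in \eqref{eq:intertwine} have underlying $\calO$-complex $W\otimes\calO\Gamma$. For the first, $w\otimes z$ stands for $w\otimes(j\otimes z)$, and for the second it stands for $(i\otimes z)\otimes w$. Let $u\in\Lambda_{(x)}$ and $v\in\Lambda'_{(y)}$. By \eqref{eq:TLambda}, the new actions on the two complexes are, respectively,
\[u(w\otimes z)v=uwv\otimes y\inv zy\qquad\text{and}\qquad u(w\otimes z)v=uwv\otimes xzy.\]
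The first has $W\otimes1\cong W$ as a direct summand. The second is a graded complex $\widetilde{W}$, with $\widetilde{W}_{(z)}=W\otimes z$. Since $W$ is indecomposable and not negligible, the Krull--Schmidt theorem shows that $W$ is a direct summand of $\widetilde{W}$. By Lemma \ref{lem:green}, the indecomposable graded summands of $\widetilde{W}$ remain indecomposable when the grading is forgotten. Therefore $W$ is isomorphic to one of them.

(b) Grade $W^\vee=\Hom_\Lambda(W,\Lambda)$ by declaring that $f$ has degree $y$ if $f(W_{(x)})\subseteq\Lambda_{(xy)}$ for all $x$. The maps $\varepsilon$ and $\eta$ of Remark \ref{rem:adjoint} then preserve the gradings. Every component of $\Lambda$ and $\Lambda'$ contains a unit, so these algebras are free on both sides over their identity components. Consequently, $W_{(1)}$ and $W^\vee_{(1)}$ have biprojective terms, and the identity components of $\varepsilon$ and $\eta$ are maps
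\[W_{(1)}\otimes_{\Lambda'_{(1)}}W^\vee_{(1)}\to\Lambda_{(1)}\qquad\text{and}\qquad\Lambda'_{(1)}\to W^\vee_{(1)}\otimes_{\Lambda_{(1)}}W_{(1)}.\]
Restriction to the identity components of the algebras preserves stable isomorphisms, quasi-isomorphisms, and homotopy equivalences. After restriction, $\varepsilon$ and $\eta$ are the direct sums of their homogeneous components. A direct sum of morphisms is invertible only if each summand is, which proves (b).
\end{proof}

\begin{corollary}\label{cor:hyperfocal}
Let $C$ be an equivalence between $A$ and $B$, and let $\mathbb{A}\subseteq iAi$ and $\mathbb{B}\subseteq jBj$ be hyperfocal subalgebras. Identify $\overline{E}$ with $\overline{D}$ via $\theta_C$. After removing a negligible summand, $iCj$ admits a $\overline{D}$-grading. Its identity component is a stable equivalence of Morita type, a two-sided tilting complex, or a Rickard equivalence between $\mathbb{A}$ and $\mathbb{B}$, according to the kind of $C$. If $C$ is a Morita equivalence, then so is this component.
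\end{corollary}

\begin{proof}
By Remark \ref{rem:indec}, we may assume that $C$ is indecomposable. Apply Theorem \ref{thm:graded} to the gradings of Theorem \ref{thm:puig}. If $C$ is a Morita equivalence, then $W_{(1)}$ is a two-sided tilting complex concentrated in degree $0$.
\end{proof}

\begin{remark}
The identity component is stable under the diagonal subalgebra $\bigoplus_x\Lambda_{(x)}\otimes\Lambda'_{(x\inv)}$, so the equivalence between $\mathbb{A}$ and $\mathbb{B}$ is equivariant. Rouquier \cite[Appendix A.2]{Ro} conjectured that a block with abelian hyperfocal subgroup is derived equivalent to its Brauer correspondent in the normalizer of that subgroup. One approach to this is to construct equivariant equivalences between hyperfocal subalgebras, as Hu, Zhang, and Zhou do in certain cases in \cite{HZZ}. The corollary shows that every derived equivalence arises in this way. It also shows that whenever Brou\'e's conjecture holds for a block, the hyperfocal subalgebras of the block and of its Brauer correspondent are derived equivalent.
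\end{remark}

We finish with normal subgroups. Let $N\trianglelefteq G$ have $p$-power index, and suppose that $G=ND$. Then $a$ is also a block idempotent of $\calO N$. The natural $G/N$-grading of $A$, with $i=a$ and the projection $D\to G/N$, is adapted, and its identity component is $\calO Na$. In particular, $\hyp(\calA)\leq D\cap N$ by Lemma \ref{lem:gradedlabel}.

\begin{corollary}\label{cor:normal}
Let $N\trianglelefteq G$ and $N'\trianglelefteq H$ have $p$-power index, with $G=ND$ and $H=N'E$. Let $C$ be an equivalence between $A$ and $B$ such that $\theta_C$ maps $(E\cap N')/\hyp(\calB)$ onto $(D\cap N)/\hyp(\calA)$. Then $G/N\cong H/N'$. Moreover, $\calO Na$ and $\calO N'b$ are stably equivalent of Morita type, derived equivalent, or splendidly Rickard equivalent, according to the kind of $C$. If $C$ is a Morita equivalence, then they are Morita equivalent.
\end{corollary}

\begin{proof}
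The map $\theta_C$ induces an isomorphism $H/N'\cong G/N$. Under this identification, the natural gradings satisfy the hypothesis of Theorem \ref{thm:graded}, which we apply to the indecomposable summand of $C$. The identity component is a direct summand of the restriction of $C$ to $N\times N'$. It therefore consists of $p$-permutation modules in the splendid case, and it is a module if $C$ is one.
\end{proof}

In the splendid case, Proposition \ref{prop:splendid} shows that the hypothesis on $\theta_C$ says that $\phi(E\cap N')=D\cap N$. In the next two situations it holds automatically.

\begin{corollary}\label{cor:principal}
If the principal blocks of $\calO G$ and $\calO H$ are stably equivalent of Morita type or derived equivalent, then $G/O^p(G)\cong H/O^p(H)$. If they are Morita equivalent, derived equivalent, or splendidly Rickard equivalent, then so are the principal blocks of $O^p(G)$ and $O^p(H)$.
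\end{corollary}

\begin{proof}
Here $D$ and $E$ are Sylow $p$-subgroups. By Remark \ref{rem:hyp}, we have $\hyp(\calA)=D\cap O^p(G)$ and $\hyp(\calB)=E\cap O^p(H)$. Apply Corollaries \ref{cor:focal} and \ref{cor:normal}.
\end{proof}

A $2$-block of the symmetric group $S_n$ of weight $w\geq1$ covers a unique block of $A_n$, which is also said to have weight $w$. For alternating groups, Marcus \cite{Ma04} treated Brou\'e's conjecture, and Brunat and Gramain \cite{BG} constructed perfect isometries between blocks of equal weight.

\begin{corollary}\label{cor:alternating}
Any two $2$-blocks of alternating groups of the same positive weight are splendidly Rickard equivalent.
\end{corollary}

\begin{proof}
Let $A$ and $B$ be the corresponding blocks of $\calO S_n$ and $\calO S_m$, of weight $w\geq1$. A defect group $D$ of $A$ is a Sylow $2$-subgroup of $S_{2w}\leq S_n$, and $\calA$ is the fusion system of $S_{2w}$ by \cite{Pu86}. Since $O^2(S_{2w})=A_{2w}$, we have $\hyp(\calA)=D\cap A_n$. Also $S_n=A_nD$. The same holds for $B$. Chuang and Rouquier \cite[Theorem 7.2]{CR} proved that blocks of symmetric groups with isomorphic defect groups are splendidly Rickard equivalent over $\mathbb{Z}_p$, and hence over $\calO$. Now apply Corollary \ref{cor:normal}.
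\end{proof}

\end{document}
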